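\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\Xf}{\mathfrak X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\sU}{\mathscr U}
\newcommand{\Oint}{\mathcal O_{int}}
\newcommand{\bc}{\mathbf c}
\newcommand{\bs}{\mathbf s}
\newcommand{\bd}{\mathbf d}
\newcommand{\coid}{B_{\bc,\bs}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
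\newcommand{\tw}{\mathrm{tw}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rh}{\hat R}
\newcommand{\ract}{\triangleleft}

\title[Classification of universal K-matrices]{Classification of universal K-matrices and of invertible solutions of the reflection equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a semisimple Lie algebra. Balagovi\'c and Kolb constructed universal K-matrices for $U_q(\g)$ from quantum symmetric pairs. We determine all universal K-matrices. They are given by the formula of Balagovi\'c and Kolb, for a generalized Satake diagram and an explicit enlarged set of parameters. The quantum symmetric pair coideal subalgebra is the largest coideal subalgebra which its K-matrix intertwines. We prove these results for all symmetrizable Kac-Moody algebras.

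In finite type we also show that every invertible solution of the twisted or untwisted reflection equation is the action of a universal K-matrix followed by a module isomorphism. This holds on any finite dimensional module on which no simple ideal of $\g$ acts trivially. Our results settle a conjecture of Regelskis and Vlaar.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\g$ be a semisimple Lie algebra, let $U=U_q(\g)$ be its quantized enveloping algebra for generic $q$, and let $\cR$ be the universal R-matrix. For a diagram automorphism $\varphi$ write $\cR^\varphi=(\id\ot\varphi)(\cR)$. By a \emph{$\varphi$-universal K-matrix} we mean an invertible element $\cK$ of the completion $\sU$ of $U$ such that
\begin{align}\label{eq:fusK}
 \Delta(\cK)=\cK_1\,\cR^\varphi\,\cK_2\,\cR_{21}.
\end{align}
It is a $\varphi$-universal K-matrix \emph{for} a right coideal subalgebra $C$ if in addition $\cK b=\varphi(b)\cK$ for all $b\in C$. Equation \eqref{eq:fusK} implies the reflection equation
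\begin{align}\label{eq:REK}
 \cK_1\,\cR^\varphi\,\cK_2\,\cR_{21}=\cR\,\cK_2\,(\cR^\varphi)_{21}\,\cK_1 .
\end{align}

Building on work of Bao and Wang \cite{BW18}, Balagovi\'c and Kolb \cite{BK} showed that Letzter's quantum symmetric pair coideal subalgebra $\coid$ of a Satake diagram $(X,\tau)$ has, for suitable parameters $\bc,\bs$, the $\tau\tau_0$-universal K-matrix
\begin{align}\label{eq:BKformula}
 \cK=\Xf\,\xi\,T_{w_X}^{-1}\,T_{w_0}^{-1}.
\end{align}
Here $\Xf$ is the quasi K-matrix, $\xi$ is a function on the weight lattice, and $\tau_0=-w_0$. Regelskis and Vlaar \cite{RV} extended the construction to generalized Satake diagrams. Appel and Vlaar \cite{AV}, using a result of \cite{BW21}, removed the bar invariance and symmetry conditions on the parameters and treated symmetrizable Kac-Moody algebras. A new construction of $\Xf$ was recently given by Kolb and Yakimov \cite{KY}.

\subsection{The classification problem}
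All of these are existence theorems. Regelskis and Vlaar conjectured a converse in two parts \cite[Section 1.1]{RV}. First, every invertible solution of \eqref{eq:REK} on the vector representation should be proportional to the action of the universal K-matrix of a generalized Satake diagram. For exceptional $\g$ this refers to a smallest fundamental representation. Second, all quasitriangular coideal subalgebras should come from such diagrams. They also predicted the parameters which occur. These include special values of $\bs$, going back to \cite{BB}, which lie outside the parameter set of \cite{BK}.

The evidence was Mudrov's solution of the reflection equation for the vector representation of $\mathfrak{gl}_n$ \cite{Mud}, together with calculations in dimension at most nine. For the twisted equation of type $\mathfrak{gl}_n$ see also \cite{AM}. A closely related problem, to classify the characters of the locally finite part of $U$, is posed in \cite[Section 4.4]{BK}. There is a semiclassical counterpart due to Lu \cite{Lu}, who related the zeros of a Poisson structure on the group to spherical twisted conjugacy classes.

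\subsection{Main results}
A \emph{K-datum} $\bd=(X,\tau,\bc,\bs,\xi)$ consists of a generalized Satake diagram, parameters as predicted in \cite{RV}, and a choice of $\xi$, see Definition \ref{def:datum}. Our first main result is the following, see Corollary \ref{cor:finite}.
\begin{quote}
\emph{For every diagram automorphism $\varphi$, formula \eqref{eq:BKformula} gives a bijection from the K-data with $\tau=\varphi\tau_0$ onto the set of all $\varphi$-universal K-matrices. The element \eqref{eq:BKformula} is a $\varphi$-universal K-matrix for a right coideal subalgebra $C$ if and only if $\varphi(C)\subseteq\coid$.}
\end{quote}
Thus the main theorem of \cite{BK} holds for a larger set of data, and this set cannot be enlarged further. We deduce the result from Theorem \ref{thm:KM}, which holds for every symmetrizable Kac-Moody algebra.

Our second main result concerns a single representation, see Theorem \ref{thm:matrix}.
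\begin{quote}
\emph{Let $V$ be a finite dimensional $U$-module on which no simple ideal of $\g$ acts trivially. The invertible solutions of \eqref{eq:REK} on $V$ are exactly the maps $\pi\circ\cK_V$, where $\cK$ is given by \eqref{eq:BKformula} for a K-datum and $\pi:V^{\tau\tau_0}\to V^\varphi$ is an isomorphism of $U$-modules.}
\end{quote}
Together the two results establish both parts of the conjecture of Regelskis and Vlaar, with two necessary qualifications. In type $D$ the factor $\pi$ need not be a scalar, and quasitriangular coideal subalgebras are determined only up to completion. We do not treat singular matrix solutions or equations with a spectral parameter.

The proofs use no case analysis by Dynkin type. The reflection equation says that $\cK$ intertwines the entries of an L-operator. Certain extremal entries lie in the Cartan part of $U$, and the resulting constraints on weights produce the involution $\Theta=-w_X\tau$. The adjacent entries then yield the generators of $\coid$. Beyond standard facts on quantum groups, the only result which we use without proof is the existence of $\Xf$ for $\bs=0$, stated as Theorem \ref{thm:cited}.

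\subsection{Organization}
Sections \ref{sec:prelim} and \ref{sec:QSP} fix the setting. In Section \ref{sec:construct} we attach a K-matrix to every K-datum and prove that $\coid$ is maximal. Section \ref{sec:rigid} is the heart of the paper. There we recover a K-datum from the reflection equation. The classification of universal K-matrices follows in Section \ref{sec:class}, and that of matrix solutions in Section \ref{sec:matrix}.

\section{Preliminaries on quantum groups}\label{sec:prelim}
We follow the conventions of \cite[Sections 2, 3]{BK}. For the standard facts recalled below see also \cite{Jan} and \cite{Lus}.

\subsection{Quantized enveloping algebras}
Let $\F$ be an algebraically closed field of characteristic zero, let $q\in\F$ be transcendental over $\Q$, and fix compatible powers $q^r$ for $r\in\Q$. Let $\g$ be the Kac-Moody algebra of a symmetrizable generalized Cartan matrix $(a_{ij})_{i,j\in I}$. We write $\alpha_i$, $h_i$ for the simple roots and coroots of a minimal realization, $Q\subseteq P$ for the root and weight lattices, $P^+$ for the dominant weights, and $W$ for the Weyl group. The invariant form $(\cdot,\cdot)$ on $P_\Q=\Q\ot P$ is nondegenerate. Choose $\varpi_i\in P$ with $\varpi_i(h_j)=\delta_{ij}$, and set $\rho=\sum_i\varpi_i$ and $q_i=q^{(\alpha_i,\alpha_i)/2}$. We write $\mu\ge\nu$ if $\mu-\nu\in Q^+$.

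The algebra $U$ has generators $E_i,F_i$ and $K_\mu$ for $\mu\in P_\Q$. The element $K_\mu$ acts on vectors of weight $\nu$ by $q^{(\mu,\nu)}$, and $K_i=K_{\alpha_i}$. With this large Cartan part, $U$ contains all the usual versions of $U_q(\g)$. The coproduct is given by
\begin{align*}
 \Delta(E_i)=E_i\ot1+K_i\ot E_i,\quad \Delta(F_i)=F_i\ot K_i^{-1}+1\ot F_i,\quad\Delta(K_\mu)=K_\mu\ot K_\mu .
\end{align*}
We use the subalgebras $U^\pm$, $U^0$, $U^\ge=U^+U^0$ and $U_i=\langle E_i,F_i,K_i^{\pm1}\rangle$. The skew derivations $r_i,{}_ir$ of $U^+$ are determined by
\begin{align}\label{eq:skew}
 (q_i-q_i^{-1})[x,F_i]=r_i(x)K_i-K_i^{-1}\,{}_ir(x).
\end{align}
For $\beta>0$ the maps ${}_ir$, $i\in I$, have no common kernel on $U^+_\beta$. We also record that
\begin{align}\label{eq:EF}
 (E_iK_i^{-1})F_i-q_i^2F_i(E_iK_i^{-1})=q_i^2\,\frac{1-K_i^{-2}}{q_i-q_i^{-1}}.
\end{align}

Let $\sigma$ be the antiautomorphism of $U$ which fixes $E_i,F_i$ and inverts each $K_\mu$. Let $\omega$ and $\tw$ be the automorphisms which invert each $K_\mu$ and satisfy
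\begin{align*}
 \omega(E_i)=-F_i,\quad\omega(F_i)=-E_i,\qquad\tw(E_i)=-K_i^{-1}F_i,\quad\tw(F_i)=-E_iK_i .
\end{align*}
The map $\omega$ reverses the coproduct. A \emph{diagram automorphism} is an isometry of the lattice $P$ which permutes the simple roots. It acts on $I$ and on $U$. If $\varphi$ is an algebra automorphism and $M$ a module, then $M^\varphi$ denotes $M$ with $u$ acting as $\varphi(u)$.

\subsection{The completion and the R-matrix}
For $\lambda\in P^+$ let $V(\lambda)$ be the simple integrable module with highest weight vector $v_\lambda$. Let $\Oint$ be the category of direct sums of such modules, and let $\sU=\prod_{\lambda}\End(V(\lambda))$ be the endomorphism algebra of its forgetful functor. It contains $U$, the algebra $\widehat{U^+}=\prod_\beta U^+_\beta$, and all functions on $P$. For $k\in\sU$ the coproduct $\Delta(k)$ is the action of $k$ on tensor products.

Lusztig's operators $T_i=T''_{i,1}$ act on $U$ and on all integrable modules, and $T_i(um)=T_i(u)T_i(m)$. They preserve $U_i$-submodules and commute with $U_i$-linear maps. On $U$ they commute with $\tw$ by \cite[Lemma 7.1]{BK}.

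Let $(y_a)$ and $(x_a)$ be homogeneous bases of $U^-$ and $U^+$ which are dual for the pairing $\langle\cdot,\cdot\rangle$ of \cite[Section 2.3]{BK}. Let $|a|$ be the weight of $x_a$, and take $x_a=y_a=1$ if $|a|=0$. Let $\kappa$ act on $M_\mu\ot M'_\nu$ by $q^{(\mu,\nu)}$. Set
\begin{align*}
 R=\sum_ay_a\ot x_a,\qquad\cR=R\,\kappa^{-1},\qquad\rh=\cR\circ\mathrm{flip}.
\end{align*}
Then $\rh$ is a braiding of $\Oint$, and for $u\in U$ one has
\begin{gather}
 \Delta(u)\cR=\cR\Delta^{\mathrm{op}}(u),\qquad\Delta(u)R=R\,(\sigma\ot\sigma)\Delta(\sigma(u)),\label{eq:Rint}\\
 (\Delta\ot\id)(\cR)=\cR_{23}\cR_{13},\qquad(\id\ot\Delta)(\cR)=\cR_{12}\cR_{13}.\label{eq:hex}
\end{gather}
Moreover, $(\omega\ot\omega)(R)=R_{21}$, and $(\tau\ot\tau)(R)=R$ for each diagram automorphism $\tau$. If $X\subseteq I$ is of finite type, with longest Weyl group element $w_X$ and root lattice $Q_X$, then \cite[Lemma 3.8]{BK} gives
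\begin{align}\label{eq:DeltaT}
 \Delta(T_{w_X}^{-1})=R_X\,(T_{w_X}^{-1}\ot T_{w_X}^{-1})=(T_{w_X}^{-1}\ot T_{w_X}^{-1})\,\kappa\,(R_X)_{21}\,\kappa^{-1},
\end{align}
where $R_X=\sum_{|a|\in Q_X}y_a\ot x_a$. Finally, let $g\in\sU$ be the function $g(\mu)=q^{(\mu,\mu)/2-(\mu,\rho)}$. Evaluation on weight vectors shows that
\begin{align}\label{eq:g}
 \Ad(g)\circ\omega=\tw,\qquad\Delta(g)=(g\ot g)\,\kappa .
\end{align}

\subsection{The equations in the Kac-Moody setting}
Let $\tau$ be a diagram automorphism, not assumed to be involutive. Set
\begin{align*}
 \psi=\omega\circ\tau^{-1},\qquad\cP=(\psi\ot\id)(\cR).
\end{align*}
Thus $\cP$ acts on $M_\mu\ot M'_\nu$ as $q^{(\tau\mu,\nu)}\sum_a\psi(y_a)\ot x_a$, and $\cP_{21}=(\psi^{-1}\ot\id)(\cR)$. For $k\in\sU$ consider the equations
\begin{align}
 \Delta(k)&=k_1\,\cP\,k_2,\label{eq:fus}\\
 k_1\,\cP\,k_2\,\cR&=\cR\,k_2\,\cP_{21}\,k_1.\label{eq:RE}
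\end{align}
The first implies the second because $\Delta(k)$ commutes with $\rh$. Up to conventions, \eqref{eq:fus} is the coproduct identity of \cite{AV} with trivial Drinfeld twist. As in \cite{AV}, one returns to \eqref{eq:fusK} by means of the longest element.

\begin{lem}\label{lem:gauge}
Let $\g$ be of finite type, $\varphi=\tau\tau_0$, and $h=T_{w_0}g$. The substitution $\cK=kh^{-1}$ turns \eqref{eq:fusK} into \eqref{eq:fus}. On each tensor product of two modules it turns \eqref{eq:REK} into \eqref{eq:RE}. Moreover, $\cK b=\varphi(b)\cK$ holds if and only if $u=\varphi(b)$ satisfies $uk=k\psi(u)$.
\end{lem}
\begin{proof}
On $U$ one has $T_{w_0}^{-1}=\tw\circ\tau_0$, so $\Ad(h^{-1})=\omega\tau_0=\psi\varphi$. This gives the last claim. As $\cR^\varphi=(\varphi^{-1}\ot\id)(\cR)$, it also gives $h_1^{-1}\cR^\varphi=\cP h_1^{-1}$. By \eqref{eq:DeltaT} and \eqref{eq:g} we have $\Delta(h^{-1})=h_1^{-1}h_2^{-1}\cR_{21}=\cR h_1^{-1}h_2^{-1}$. Inserting these relations proves the other two claims.
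\end{proof}

\subsection{The L-operator}
The following way to pass from the reflection equation to a coideal is well known, see for example \cite{KS}. Let $M\in\Oint$ and let $k:M\to M$ be linear. We regard $\mathbb L=\cR\,k_2\,\cP_{21}$ as a map $M\to U\ot M$. For $v\in M_\eta$ and $f\in(M_{\eta'})^*$, extended by zero to the other weight spaces, the corresponding \emph{entry} of $\mathbb L$ is
\begin{align}\label{eq:entry}
 \ell_{f,v}=\sum_{a,b}f(x_a\,k\,x_bv)\;y_aK_{|a|-\eta'}\,\psi^{-1}(y_b)K_{\tau\eta}\ \in U.
\end{align}
The sum is finite because $U^+$ acts locally nilpotently.

\begin{lem}\label{lem:L}
The entries of $\mathbb L$ span a right coideal of $U$. If $k':M'\to M'$ is linear, then \eqref{eq:RE} holds on $M'\ot M$, with $k'$ in the first factor, if and only if $\ell k'=k'\psi(\ell)$ for all entries $\ell$ of $\mathbb L$.
\end{lem}
\begin{proof}
By \eqref{eq:hex} one has $(\Delta\ot\id)(\mathbb L)=\cR_{23}\mathbb L_{13}\cP_{32}$, which proves the first claim. The second follows from $(\psi\ot\id)(\mathbb L)=\cP k_2\cR$.
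\end{proof}

\section{Quantum symmetric pairs}\label{sec:QSP}
We first define $\coid$ without the customary restrictions on the diagram and the parameters. These restrictions will later be derived from the reflection equation.

\subsection{The coideal subalgebras}
A \emph{compatible pair} $(X,\tau)$ consists of a subset $X\subseteq I$ of finite type and a diagram automorphism $\tau$ with $\tau^2=\id$ and $\tau\alpha_j=-w_X\alpha_j$ for all $j\in X$. Then $\Theta=-w_X\tau$ is an involution of $P_\Q$ which fixes $Q_X$ pointwise. It also fixes $\beta=\alpha_i-\alpha_{\tau(i)}$ for all $i\in I$, because $\Theta\beta-\beta$ lies in $Q_X$ and is negated by $\Theta$. Set
\begin{align*}
 I_{ns}=\{i\in I\mid\Theta\alpha_i=-\alpha_i\}.
\end{align*}
Let $\cM_X$ be the algebra generated by the $U_j$ with $j\in X$, and let $\cM_X^\pm=\cM_X\cap U^\pm$. Let $U^0_\Theta$ be the span of the $K_\mu$ with $\Theta\mu=\mu$. Put $\cH=\cM_XU^0_\Theta$ and $\cH^+=\cM^+_XU^0_\Theta$.

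Let $\bc\in(\F^\times)^{I\setminus X}$ and $\bs\in\F^{I_{ns}}$, and put $s_i=0$ for $i\notin I_{ns}$. Define $B_j=F_j$ for $j\in X$ and
\begin{align*}
 B_i=F_i-c_iT_{w_X}(E_{\tau(i)})K_i^{-1}+s_iK_i^{-1}\qquad\text{for }i\in I\setminus X.
\end{align*}
Let $\coid$ be the algebra generated by $\cH$ and the $B_i$. Our $c_i$ is the scalar $c_is(\tau(i))$ of \cite{BK}.

For $i\notin X$ and $j\in X$ one has $T_j^{-1}T_{w_X}(E_i)\in U^+$. Hence \cite[38.1.6]{Lus} gives the first of the relations
\begin{align}\label{eq:rT}
 r_j(T_{w_X}(E_i))=0,\qquad\langle T_{w_X}^{-1}(F_i),E_jU^+\rangle=0,
\end{align}
and the second follows by applying $\sigma\omega$. By the first relation, $\Delta(T_{w_X}(E_i))$ has no component whose second factor has nonzero weight in $Q_X$. Therefore, for all $i\in I$,
\begin{align}\label{eq:DeltaB}
 \Delta(B_i)=B_i\ot K_i^{-1}+1\ot F_i+\Upsilon_i,\qquad\Upsilon_i\in\cH^+\ot\sum_{\beta>0}U^+_\beta K_i^{-1}.
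\end{align}
In particular $\coid$ is a right coideal subalgebra. For $i\in I$, $j\in X$ and $\Theta\mu=\mu$ one has, as in \cite[Section 5]{Kol14},
\begin{align}\label{eq:easyrel}
 K_\mu B_i=q^{-(\mu,\alpha_i)}B_iK_\mu,\qquad[E_j,B_i]=\delta_{ij}\frac{K_j-K_j^{-1}}{q_j-q_j^{-1}}.
\end{align}
Indeed, for $i\notin X$ an application of $T_{w_X}^{-1}$ shows that $E_j$ commutes with $T_{w_X}(E_{\tau(i)})K_i^{-1}$.

\begin{defi}\label{def:datum}
A K-datum is a tuple $\bd=(X,\tau,\bc,\bs,\xi)$, with $(X,\tau)$, $\bc$, $\bs$ as above and $\xi:P\to\F^\times$, subject to the following conditions.
\begin{enumerate}
\item[(K1)] There are no $i,j\in I$ with $\Theta\alpha_i=-\alpha_i-\alpha_j$ and $a_{ij}=-1$.
\item[(K2)] If $(\alpha_i,\Theta\alpha_i)=0$, then $c_i=c_{\tau(i)}$.
\item[(K3)] If $i,j\in I_{ns}$, $a_{ij}$ is odd, and $s_j\neq0$, then
\begin{align*}
 (q_i-q_i^{-1})^2s_i^2=(q_i^m+2+q_i^{-m})\,q_ic_i
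\end{align*}
for some odd $m$ with $1\le m\le-a_{ij}$.
\item[(K4)] With $c_j=1$ for $j\in X$, one has for all $\mu,\nu\in P$ and $i\in I$
\begin{align*}
 \xi(\mu+\nu)=q^{-(\mu+\Theta\mu,\nu)}\xi(\mu)\xi(\nu),\qquad\xi(\alpha_i)=q^{-(\alpha_i,\Theta\alpha_i)}c_i .
\end{align*}
\end{enumerate}
\end{defi}

Condition (K1) says that $(X,\tau)$ is a generalized Satake diagram in the sense of \cite{RV}. The parameter set of \cite{BK} consists of those $\bs$ for which the hypothesis of (K3) never holds. A function as in (K4) is $q^{-(\mu+\Theta\mu,\mu)/2}$ times a character of $P$ with prescribed restriction to $Q$. It therefore exists and is unique up to a character of $P/Q$. The functions chosen in \cite[Section 8.1]{BK} are of this form.

\subsection{Two lemmas}
For $i\in I_{ns}$ and $z\in\F$ set $B_i(z)=F_i-c_iE_iK_i^{-1}+zK_i^{-1}$. Let $V_n$ be the simple $U_i$-module of dimension $n+1$ and highest weight $q_i^n$, and put
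\begin{align*}
 p_{i,n}(z,y)=\det\big(y-B_i(z)\,\big|\,V_n\big).
\end{align*}
The eigenvalue formula in the next proof goes back to Koornwinder \cite{Koo}.

\begin{lem}\label{lem:eigen}
Condition {\upshape(K3)} holds if and only if $s_j\,p_{i,-a_{ij}}(s_i,s_i)=0$ for all distinct $i,j\in I_{ns}$.
\end{lem}
\begin{proof}
Write $z=a+b$ with $ab=q_ic_i/(q_i-q_i^{-1})^2$. We claim that the eigenvalues of $B_i(z)$ on $V_n$, with multiplicity, are $aq_i^m+bq_i^{-m}$ for $m=-n,-n+2,\dots,n$. For $n=0$ this is clear. For $n=1$ it holds because the trace is $(q_i+q_i^{-1})z$ and the determinant is $z^2+q_ic_i$.

Now $\Delta(B_i(z))=B_i(z)\ot K_i^{-1}+1\ot B_i(0)$. So on $V_n\ot V_1$ the element $B_i(z)$ is block triangular, with one diagonal block $B_i(z')|_{V_1}$ for each eigenvalue $z'$ on $V_n$. The claim follows by induction from $V_n\ot V_1\cong V_{n+1}\oplus V_{n-1}$.

One has $z=aq_i^m+bq_i^{-m}$ if and only if $m=0$ or $b=aq_i^m$. Finally, $b/a\in\{q_i^m,q_i^{-m}\}$ is equivalent to $z^2=(q_i^m+2+q_i^{-m})ab$.
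\end{proof}

\begin{lem}\label{lem:generate}
Let $\lambda\in P^+$ and $M\in\Oint$. Then $v_\lambda\ot M$ generates $V(\lambda)\ot M$ as a module over $\psi(\coid)$. In particular $V(\lambda)=\psi(\coid)v_\lambda$.
\end{lem}
\begin{proof}
Let $Z$ be the submodule generated by $v_\lambda\ot M$. It is a $\coid$-submodule of the integrable module $(V(\lambda)\ot M)^\psi$. Since $\cM_X\subseteq\coid$, it is stable under the operators $T_{w_X}^{\pm1}$ of that module, and hence under $\psi(T_{w_X}^{-1}(\coid))$.

For each $i\in I$ this algebra contains an element $D_i\in F_iK_{\mu}+U^\ge$ for some $\mu$. Indeed, take $F_i$ if $i\in X$, and a multiple of $\psi(T_{w_X}^{-1}(B_i))$ otherwise. Then
\begin{align*}
 \Delta(D_i)\in F_iK_\mu\ot K_{\mu-\alpha_i}+U^\ge\ot U .
\end{align*}
Induction on the height of $\beta$ now gives $V(\lambda)_{\lambda-\beta}\ot M\subseteq Z$ for all $\beta\in Q^+$.
\end{proof}

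\section{Construction of the K-matrices}\label{sec:construct}
Throughout this section $\bd=(X,\tau,\bc,\bs,\xi)$ is a K-datum. Put $B_i'=\sigma\tau(B_{\tau(i)})$. Thus $B'_j=F_j$ for $j\in X$ and
\begin{align*}
 B_i'=F_i-c_{\tau(i)}K_iT_{w_X}^{-1}(E_{\tau(i)})+s_iK_i\qquad\text{for }i\notin X.
\end{align*}
A \emph{quasi K-matrix} for $\coid$ is an element $\Xf=\sum_\beta\Xf_\beta\in\widehat{U^+}$ with $\Xf_0=1$ which commutes with $\cH$ and satisfies
\begin{align}\label{eq:quasiK}
 B_i\,\Xf=\Xf\,B_i'\qquad\text{for all }i\in I.
\end{align}
Commutation with $U^0_\Theta$ means that $\Xf_\beta=0$ unless $\Theta\beta=-\beta$. We rely on the following extension of \cite[Theorem 6.10]{BK}.

\begin{thm}[{\cite[Section 7]{AV}, see also \cite[Section 3.2]{Kol22}}]\label{thm:cited}
If {\upshape(K1)} and {\upshape(K2)} hold, then $B_{\bc,0}$ has a quasi K-matrix.
\end{thm}

In \cite{Kol22} the element $B'_i$ is written in terms of the bar involution. The two expressions agree because $T_{w_X}^{-1}(E_i)=(-1)^{\alpha_i(2\rho_X^\vee)}q^{(2\rho_X,\alpha_i)}\overline{T_{w_X}(E_i)}$, see \cite[Section 7.2]{BK}. The theorem passes from the ground field $\Q(q)$ to $\F$ by Zariski density, since \eqref{eq:quasiK} and \eqref{eq:skew} determine each $\Xf_\beta$ recursively as a polynomial in $\bc$.

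\subsection{The coproduct formula}
In this subsection and the next we assume that $\coid$ has a quasi K-matrix $\Xf$. Theorem \ref{thm:quasiK} will show that this is always so. Define
\begin{align}\label{eq:kd}
 k=k_\bd=\Xf\,\xi\,T_{w_X}^{-1}\,g\ \in\sU .
\end{align}
By (K4), for $x\in U^+_\beta$ and $y\in U^-_{-\beta}$ one has
\begin{align}\label{eq:Adxi}
 \Ad(\xi)(x)=\xi(\beta)\,xK_{-\beta-\Theta\beta},\qquad\Ad(\xi)(y)=\xi(\beta)^{-1}K_{\beta+\Theta\beta}\,y .
\end{align}
Each $\Xf_\beta$ commutes with $\cM_X$ and hence with $T_{w_X}$. Consequently
\begin{align}\label{eq:kd2}
 k=\xi\,T_{w_X}^{-1}\,\Xf'\,g,\qquad\text{where }\Xf'=\sum_\beta\xi(\beta)^{-1}\Xf_\beta .
\end{align}
In particular,
\begin{align}\label{eq:kv}
 kv_\lambda=\xi(w_X\lambda)g(\lambda)\,T_{w_X}^{-1}v_\lambda .
\end{align}

\begin{prop}\label{prop:exist}
The element $k$ satisfies $bk=k\psi(b)$ for all $b\in\coid$, and it solves \eqref{eq:fus}.
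\end{prop}
\begin{proof}
The first claim is essentially the calculation in \cite[Theorem 7.5]{BK}. By \eqref{eq:g} it suffices to show that $\zeta=\Ad(\xi)\circ T_{w_X}^{-1}\circ\tw\circ\tau$ fixes $\cH$ pointwise and maps $B_i$ to $B'_i$.

We have $\zeta(K_\mu)=K_{\Theta\mu}$. For $j\in X$, relation \eqref{eq:Adxi} gives $\zeta(E_j)=\Ad(\xi)(K_jE_jK_j)=E_j$ and $\zeta(F_j)=\Ad(\xi)(K_j^{-1}F_jK_j^{-1})=F_j$. For $i\notin X$ we obtain
\begin{align*}
 \zeta(B_i)&=\Ad(\xi)\big((-T_{w_X}^{-1}(E_{\tau(i)})+c_iK_i^{-1}F_i+s_i)K_{-\Theta\alpha_i}\big)\\
 &=-\xi(w_X\alpha_{\tau(i)})\,T_{w_X}^{-1}(E_{\tau(i)})K_i+F_i+s_iK_i .
\end{align*}
For $\beta\in Q_X$, condition (K4) gives $\xi(\mu+\beta)=q^{(\mu,\mu)-(\mu+\beta,\mu+\beta)}\xi(\mu)$. Hence $\xi(w_X\alpha_{\tau(i)})=\xi(\alpha_{\tau(i)})=q^{-(\alpha_i,\Theta\alpha_i)}c_{\tau(i)}$, and so $\zeta(B_i)=B'_i$.

Now let $Z=k_1\cP k_2$ and $b\in\coid$. We use $b_{(1)}\in\coid$ twice, and in between the image of the first relation in \eqref{eq:Rint} under $\psi\ot\id$. This gives
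\begin{align*}
 Z\,\Delta(\psi(b))=k_1\cP\,(\psi(b_{(2)})\ot b_{(1)})\,k_2=k_1(\psi(b_{(1)})\ot b_{(2)})\,\cP k_2=\Delta(b)\,Z .
\end{align*}
The operator $\Delta(k)$ satisfies the same relation. By Lemma \ref{lem:generate} it remains to compare $Z$ and $\Delta(k)$ on vectors $v_\lambda\ot m$. As $\psi(y_a)\in U^+$, we have $Z(v_\lambda\ot m)=kv_\lambda\ot K_{\tau\lambda}km$.

Write $T=T_{w_X}$. Applying the coproducts of the four factors in \eqref{eq:kd2} one after the other gives
\begin{align*}
 v_\lambda\ot m&\mapsto gv_\lambda\ot K_\lambda gm\mapsto gv_\lambda\ot K_\lambda\Xf'gm\\
 &\mapsto T^{-1}gv_\lambda\ot K_{w_X\lambda}T^{-1}\Xf'gm\mapsto kv_\lambda\ot K_{\tau\lambda}km .
\end{align*}
The third step uses \eqref{eq:DeltaT} and $F_jT^{-1}v_\lambda=0$ for $j\in X$. The fourth uses (K4) and $\Theta w_X\lambda=-\tau\lambda$.
\end{proof}

By Lemma \ref{lem:generate}, the intertwining property and \eqref{eq:kv} determine $k$. In particular the quasi K-matrix is unique.

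\subsection{Maximality of $\coid$}
For a word $J=(j_1,\dots,j_n)$ in $I$ write $|J|=n$, $F_J=F_{j_1}\cdots F_{j_n}$ and $B_J=B_{j_1}\cdots B_{j_n}$. Fix a set $\cJ$ of words such that the $F_J$, $J\in\cJ$, form a basis of $U^-$. The spaces $U_{\le n}=\sum_{|J|\le n}F_JU^\ge$ form an algebra filtration of $U$, and $B_J\in F_J+U_{\le|J|-1}$. The second half of the next proof is a filtration argument of the kind introduced by Letzter \cite{Let}, compare \cite[Section 6]{Kol14}.

\begin{prop}\label{prop:max}
The algebra $\coid$ is the largest right coideal of $U$ contained in $\cA=\{u\in U\mid uk=k\psi(u)\}$. Moreover,
\begin{align}\label{eq:PBW}
 \coid\cap U_{\le n}=\bigoplus_{J\in\cJ,\ |J|\le n}B_J\cH^+\qquad\text{for all }n\ge0,
\end{align}
and the $B_J$, $J\in\cJ$, are free over $\cH^+$. In particular $\coid\cap U^\ge=\cH^+$.
\end{prop}
\begin{proof}
Let $C$ be the sum of all right coideals in $\cA$. It is a subalgebra, and it contains $\coid$. Evaluation on the vectors $v_\lambda$ shows by \eqref{eq:kv} that $K_\mu\in\cA$ implies $\Theta\mu=\mu$.

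We first prove $C\cap U^\ge=\cH^+$. By the coideal property, $C\cap U^\ge$ is spanned by nonzero elements $xK_\mu$ with $x\in U^+$. For such an element and any $\lambda\in P^+$ one has
\begin{align*}
 k\psi(xK_\mu)v_\lambda=xK_\mu kv_\lambda\in\cM_Xv_\lambda=k(\cM_Xv_\lambda).
\end{align*}
Hence $\psi(x)v_\lambda\in\cM_Xv_\lambda$. Taking all $\lambda(h_i)$ large, we get $x\in\cM_X^+$. Let $\beta\in Q_X$ be a maximal weight occurring in $x$. The component of $\Delta(xK_\mu)$ in $U\ot U^+_\beta K_\mu$ is $K_{\beta+\mu}\ot x_\beta K_\mu$. Thus $K_{\beta+\mu}\in C$, so $\Theta\mu=\mu$ and $xK_\mu\in\cH^+$.

Now let $b=\sum_{J\in\cJ}F_Jp_J\in C\cap U_{\le n}$ with $p_J\in U^\ge$. For $J\in\cJ$ of length $n$ define a functional $f_J$ on $U$ by $f_J(F_{J'}p)=\delta_{JJ'}\varepsilon(p)$ for $J'\in\cJ$ and $p\in U^\ge$. Since $\Delta(F_{J'})\in1\ot F_{J'}+U\ot U_{\le|J'|-1}$, we get
\begin{align*}
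 p_J=(\id\ot f_J)\Delta(b)\in C\cap U^\ge=\cH^+ .
\end{align*}
Therefore $b-\sum_{|J|=n}B_Jp_J\in C\cap U_{\le n-1}$. Induction on $n$ gives $C=\coid$ and \eqref{eq:PBW}. Freeness follows by comparing leading terms.
\end{proof}

The proof also shows the following. If the words occurring in $b=\sum F_Jp_J$ only use letters from a subset of $I$, then the same holds for the expansion \eqref{eq:PBW} of $b$.

\subsection{The quasi K-matrix for all K-data}
In this subsection $B_i$ and $B_i'$ denote the elements for the parameters $(\bc,0)$. By Theorem \ref{thm:cited}, Proposition \ref{prop:max} applies to $B_{\bc,0}$. We need a character of this algebra. In finite and affine type the characters were recently classified by Schl\"osser \cite{Sch}, using explicit defining relations. The argument below works for all Cartan matrices.

\begin{lem}\label{lem:char}
There is a character $\chi$ of $B_{\bc,0}$ with $\chi|_\cH=\varepsilon$ and $\chi(B_i)=s_i$ for all $i\in I$.
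\end{lem}
\begin{proof}
Let $\tilde B$ be the algebra generated by $\cH^+$ and symbols $b_i$, $i\in I$, subject to the relations \eqref{eq:easyrel} with $b_i$ in place of $B_i$. It has a character $\tilde\chi$ with $\tilde\chi|_{\cH^+}=\varepsilon$ and $\tilde\chi(b_i)=s_i$, and it maps onto $B_{\bc,0}$.

Let $S_{ij}$ be the quantum Serre polynomial. Suppose that for each pair $i\ne j$ we are given an element $z_{ij}$ in the kernel of $\tilde B\to B_{\bc,0}$ such that
\begin{align*}
 z_{ij}\in S_{ij}(b_i,b_j)+\sum_{|J|\le1-a_{ij}}b_J\cH^+ .
\end{align*}
Modulo these elements, $\tilde B$ is spanned by the $b_J\cH^+$ with $J\in\cJ$. By Proposition \ref{prop:max} the $z_{ij}$ therefore generate the kernel. It suffices to choose them such that $\tilde\chi(z_{ij})=0$.

Since $S_{ij}(B_i,B_j)\in U_{\le1-a_{ij}}$, relation \eqref{eq:PBW} provides a choice of $z_{ij}$ which involves only $b_i$, $b_j$ and $\cH^+$.

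\smallskip\noindent\textbf{Case 1: $i,j\notin I_{ns}$.} Then $s_i=s_j=0$. So $\tilde\chi(z_{ij})$ is the counit of the image of $z_{ij}$ in $U$, which is zero.

\smallskip\noindent\textbf{Case 2: exactly one of $i,j$ lies in $I_{ns}$.} Then $\beta=(1-a_{ij})\alpha_i+\alpha_j$ satisfies $\Theta\beta\neq-\beta$. Hence $(\mu,\beta)\ne0$ for some $\mu$ with $\Theta\mu=\mu$. Passing to a component for conjugation by $K_\mu$, we may assume $K_\mu z_{ij}K_\mu^{-1}=q^{-(\mu,\beta)}z_{ij}$. Then $\tilde\chi(z_{ij})=0$.

\smallskip\noindent\textbf{Case 3: $i,j\in I_{ns}$.} Let $n=-a_{ij}$ and consider the right adjoint action $x\ract u=S(u_{(1)})xu_{(2)}$. From $xu=u_{(1)}(x\ract u_{(2)})$ and $\Delta(B_i)=B_i\ot K_i^{-1}+1\ot B_i$ we get
\begin{align*}
 xB_i=B_i\,(x\ract K_i^{-1})+x\ract B_i .
\end{align*}
One has $F_j\ract E_i=0=(E_jK_j^{-1})\ract F_i$. By the Serre relations, each of $F_j$ and $E_jK_j^{-1}$ thus generates a right $U_i$-module $Y$ dual to $V_n$. Consider the map $\F[z]\ot Y\to U$, $z^r\ot x\mapsto B_i^rx$. It transforms multiplication by $z$ into left multiplication by $B_i$, and the operator $\ract B_i(z)$ into right multiplication by $B_i$.

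Write $p_{i,n}(z,y)=\sum p_{rt}z^ry^t$. The Cayley-Hamilton theorem gives $\sum p_{rt}B_i^rxB_i^t=0$ for $x\in Y$, and hence for $x=B_j$. The part of $p_{i,n}$ of top degree is
\begin{align*}
 \det(y-zK_i^{-1}\,|\,V_n)=(y-q_i^{-n}z)(y-q_i^{-n+2}z)\cdots(y-q_i^nz).
\end{align*}
Up to sign its coefficients are those of $S_{ij}$. So we may take $z_{ij}=\pm\sum p_{rt}b_i^rb_jb_i^t$. Then $\tilde\chi(z_{ij})=\pm s_jp_{i,n}(s_i,s_i)=0$ by Lemma \ref{lem:eigen}.
\end{proof}

We now apply $\chi$ to the tensor quasi K-matrix of \cite{BW18}, \cite{Kol20}. This device is due to Dobson and Kolb \cite[Section 3.5]{DK}. We give the argument in full because our set of parameters is larger.

\begin{thm}\label{thm:quasiK}
For every K-datum the algebra $\coid$ has a quasi K-matrix. Hence Propositions \ref{prop:exist} and \ref{prop:max} hold for every K-datum.
\end{thm}
\begin{proof}
Let $\Xf$ be the quasi K-matrix of $B_{\bc,0}$ and set
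\begin{align*}
 \mathbb X=\Delta(\Xf)\,R\,(\Xf^{-1}\ot1)=\sum_{\beta\in Q^+}\mathbb X_\beta,\qquad\mathbb X_\beta\in\sU\ot U^+_\beta,\quad\mathbb X_0=1\ot1 .
\end{align*}
The identities below are read in $\sU\ot U$, one weight of the second factor at a time. By \eqref{eq:DeltaB} we have
\begin{align*}
 (\sigma\ot\sigma)\Delta(\sigma(B_i'))=B_i'\ot K_i+1\ot F_i+\Upsilon_i',\qquad\Upsilon'_i\in\cH^+\ot U^+K_i .
\end{align*}
So \eqref{eq:quasiK} and \eqref{eq:Rint} give
\begin{align}\label{eq:tensorX}
 (B_i\ot K_i^{-1}+1\ot F_i+\Upsilon_i)\,\mathbb X=\mathbb X\,(B_i\ot K_i+1\ot F_i+\Upsilon'_i).
\end{align}
Insert \eqref{eq:skew} and compare the terms with second factor in $U^+K_i^{-1}$. This yields
\begin{align*}
 (\id\ot{}_ir)(\mathbb X)=-(q_i-q_i^{-1})\big(B_i\ot1+(1\ot K_i)\Upsilon_i\big)\mathbb X .
\end{align*}
The ${}_ir$ have no common kernel in positive weight, so induction shows that $\mathbb X_\beta\in B_{\bc,0}\ot U^+_\beta$.

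We may thus define $\Xf^\bs=(\chi\ot\id)(\mathbb X)\in\widehat{U^+}$. Since $\chi=\varepsilon$ on $\cH^+$, applying $\chi\ot\id$ to \eqref{eq:tensorX} gives
\begin{align*}
 (B_i+s_iK_i^{-1})\,\Xf^\bs=\Xf^\bs\,(B'_i+s_iK_i).
\end{align*}
This is \eqref{eq:quasiK} for the parameters $(\bc,\bs)$. Finally, $\cH$ is a $\sigma$-stable Hopf subalgebra which commutes with $\Xf$. Hence $\Delta(u)\mathbb X=\mathbb X\,(\sigma\ot\sigma)\Delta(\sigma(u))$ for $u\in\cH$. Applying $\chi\ot\id$ gives $u\Xf^\bs=\Xf^\bs u$.
\end{proof}

\section{From the reflection equation to a K-datum}\label{sec:rigid}
We now turn to the converse. Let $\tau$ be any diagram automorphism and $\psi=\omega\tau^{-1}$. With a view to Section \ref{sec:matrix} we assume only the reflection equation, and only on sufficiently many modules.

\begin{defi}
A reflection family is a family of pairs $(M,k_M)$, with $M\in\Oint$ simple and $k_M\in\mathrm{GL}(M)$, which has the following properties.
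\begin{enumerate}
\item Equation \eqref{eq:RE} holds on $M'\ot M$ for any two members, equal or not.
\item For some integer $N\ge1$, every element of $NP^+$ is the highest weight of a member.
\end{enumerate}
\end{defi}

Fix a reflection family. We write $k$ for each $k_M$, and $V(\lambda)$ for any member of highest weight $\lambda$. Let $\cA$ be the algebra of all $u\in U$ such that $uk=k\psi(u)$ on every member. By Lemma \ref{lem:L} it contains the entries \eqref{eq:entry} of all members.

\subsection{The involution $\Theta$}
The \emph{support} of a member $M$ is the set of pairs $(\nu,\nu')$ for which the component $M_\nu\to M_{\nu'}$ of $k$ is nonzero. A pair $(\eta,\eta')$ in the support is a \emph{corner} if the support contains no other pair $(\nu,\nu')$ with $\nu\ge\eta$ and $\nu'\le\eta'$. For each $\nu$ the space $\bigoplus_{\eta\ge\nu}M_\eta$ is finite dimensional. Hence for every $(\nu,\nu')$ in the support there is a corner $(\eta,\eta')$ with $\eta\ge\nu$ and $\eta'\le\nu'$.

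\begin{lem}\label{lem:corner}
There exists $w\in W$ such that $\Theta=-w\tau^{-1}$ is an involution and the following statements hold.
\begin{enumerate}
\item For each member $V(\lambda)$, the pair $(\lambda,w\lambda)$ is in the support and $K_{\tau\lambda-w\lambda}$ is an entry.
\item One has $K_\mu\in\cA$ if and only if $\Theta\mu=\mu$.
\item If $(\nu,\nu')$ is in the support of a member, then $\Theta$ negates $\nu'-w\nu$.
\item If $(\nu,\nu')$ is in the support of $M$, then $\nu'\ge w\eta$ for some weight $\eta\ge\nu$ of $M$.
\end{enumerate}
\end{lem}
\begin{proof}
As $\psi(K_\mu)=K_{-\tau^{-1}\mu}$, we have
\begin{align}\label{eq:KinA}
 K_\mu\in\cA\iff(\mu,\tau\nu+\nu')=0\text{ for all }(\nu,\nu')\text{ in all supports.}
\end{align}
If $(\eta,\eta')$ is a corner, then only the term with $|a|=|b|=0$ survives in \eqref{eq:entry}. So $K_{\tau\eta-\eta'}$ is an entry, and it lies in $\cA$. For any two corners $(\eta,\eta')$ and $(\nu,\nu')$, of any two members, we obtain
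\begin{align*}
 (\tau\eta-\eta',\tau\nu+\nu')=0=(\tau\nu-\nu',\tau\eta+\eta').
\end{align*}
Adding and subtracting these equations gives
\begin{align}\label{eq:twocorners}
 (\eta,\nu)=(\eta',\nu'),\qquad(\tau\eta,\nu')=(\eta',\tau\nu).
\end{align}

Each member $V(\lambda)$ has a corner of the form $(\lambda,\lambda')$. By \eqref{eq:twocorners} the weights $\lambda'$ and $\lambda$ have the same norm, so $\lambda'\in W\lambda$ by \cite[Proposition 11.4]{Kac}. Fix one such corner for the highest weight $N\rho$ and write its second component as $wN\rho$. For any other such corner, \eqref{eq:twocorners} gives $(\lambda-w^{-1}\lambda',\rho)=0$. Since $\lambda-w^{-1}\lambda'\in Q^+$, we get $\lambda'=w\lambda$. This proves (1).

The set $NP^+$ spans $P_\Q$. The second equation in \eqref{eq:twocorners} therefore says that the isometry $\Theta$ is self-adjoint. Thus $\Theta^2=\id$, and $P_\Q$ is the orthogonal sum of the $\pm1$-eigenspaces $P_\pm$ of $\Theta$.

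The vectors $\tau\lambda\mp w\lambda=(1\pm\Theta)\tau\lambda$, for $\lambda\in NP^+$, span $P_\pm$. By (1) and \eqref{eq:KinA}, the vectors $\tau\nu+\nu'$ from all supports lie in $P_-$ and span it. This proves (2). It also proves (3), because $\tau\nu+w\nu\in P_-$.

For a corner $(\eta,\eta')$ we have $\tau\eta-\eta'\in P_+$ by (2), so $\eta'-w\eta\in P_+$. Together with (3) this gives $\eta'=w\eta$, and (4) follows.
\end{proof}

\subsection{The subset $X$}
Let $U^0_\Theta$ be the span of the $K_\mu$ with $\Theta\mu=\mu$. Let $\cE\subseteq\cA$ be the algebra generated by $U^0_\Theta$ and the entries of all members. Define
\begin{align*}
 X=\{j\in I\mid\Theta\alpha_j>0\}.
\end{align*}

\begin{lem}\label{lem:X}
The pair $(X,\tau)$ is compatible, $w=w_X$, and $\cH\subseteq\cE$. On each member $V(\lambda)$ the vector $kv_\lambda$ is a nonzero multiple of $T_{w_X}^{-1}v_\lambda$.
\end{lem}
\begin{proof}
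Let $j\in X$ and $i=\tau^{-1}(j)$. Then $w\alpha_i=-\Theta\alpha_j$ and $w^{-1}\alpha_j=-\tau^{-1}\Theta\alpha_j$ are negative roots. We compute two entries for $V(\lambda)$ with $\lambda=N\rho$.

By Lemma \ref{lem:corner}(4), all weights occurring in $kv_\lambda$ or in $kF_iv_\lambda$ are $\ge w\lambda$. Neither $\alpha_j$ nor $w\alpha_i$ is negated by $\Theta$. So by Lemma \ref{lem:corner}(3), neither $(\lambda,w\lambda+\alpha_j)$ nor $(\lambda-\alpha_i,w\lambda)$ is in the support.

Let $u\ne0$ be the component of $kv_\lambda$ of weight $w\lambda$. As $(w\lambda,\alpha_j)<0$, we have $E_ju\neq0$. Take $v=v_\lambda$ and $f$ of weight $w\lambda+\alpha_j$ with $f(E_ju)\ne0$. In \eqref{eq:entry} only the term with $|a|=\alpha_j$, $|b|=0$ survives. It is a nonzero multiple of $F_jK_{\tau\lambda-w\lambda}$.

Next take $v=F_iv_\lambda$ and $f$ of weight $w\lambda$ with $f(u)\ne0$. Now only the term with $|a|=0$, $|b|=\alpha_i$ survives. It is a nonzero multiple of $E_jK_j^{-1}K_{\tau\lambda-w\lambda}$.

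Hence $F_j$ and $E_jK_j^{-1}$ lie in $\cE$. By \eqref{eq:EF} so does $K_j^{-2}$, and Lemma \ref{lem:corner}(2) gives
\begin{align*}
 \Theta\alpha_j=\alpha_j\qquad\text{for all }j\in X .
\end{align*}
In particular $U_j\subseteq\cE$.

The element $w^{-1}$ makes every positive real root in $Q_X$ negative. There are hence only finitely many such roots, and $X$ is of finite type. Consider $-w_X\Theta=w_Xw\tau^{-1}$. For $j\in X$ it maps $\alpha_j$ to $-w_X\alpha_j>0$. For $j\notin X$ the root $-\Theta\alpha_j$ is positive and does not lie in $Q_X$, so its image under $w_X$ is positive. Thus $w_Xw$ maps all simple roots to positive roots, and $w=w_X$.

Now $\tau^{-1}\alpha_j=-w_X\alpha_j$ for $j\in X$. So $\tau(X)=X$ and $\tau$ commutes with $w_X$. From $\Theta^2=\id$ we get $\tau^2=\id$. Hence $(X,\tau)$ is compatible and $\cH\subseteq\cE$.

Finally, on any member all weights of $kv_\lambda$ are $\ge w_X\lambda$, so $kv_\lambda\in\cM_Xv_\lambda$. Moreover $F_jkv_\lambda=-kE_{\tau(j)}v_\lambda=0$ for $j\in X$. So $kv_\lambda$ is a lowest weight vector of the simple $\cM_X$-module $\cM_Xv_\lambda$.
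\end{proof}

\subsection{The generators $B_i$}
By Lemma \ref{lem:X}, each $k:M^\psi\to M$ is an $\cM_X$-linear map between integrable modules. It thus commutes with $T_{w_X}$, and therefore
\begin{align}\label{eq:TA}
 T_{w_X}(\cA)\subseteq\cA .
\end{align}

\begin{lem}\label{lem:Bi}
There exist $\bc\in(\F^\times)^{I\setminus X}$ and $\bs\in\F^{I_{ns}}$ with $\coid\subseteq\cA$. Moreover, $F_i\in\cE+U^\ge$ for all $i\in I$.
\end{lem}
\begin{proof}
Fix $i\notin X$ and let $\lambda=N\varpi_i$. Then $w_X\lambda=\lambda$ and $kv_\lambda\in\F^\times v_\lambda$. Let $f$ be the coefficient of $v_\lambda$. The space $Y=\cM_XF_iv_\lambda$ is a simple $\cM_X$-module, and it is the sum of the weight spaces of $V(\lambda)$ with weight in $\lambda-\alpha_i-Q_X$.

By Lemma \ref{lem:corner}(4) all weights of $kF_iv_\lambda$ are $\ge\lambda-w_X\alpha_i$. Hence
\begin{align*}
 kF_iv_\lambda=v'+tv_\lambda\qquad\text{with }v'\in Y,\ t\in\F .
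\end{align*}
The vector $v'$ is nonzero because $k$ is injective. It is annihilated by all $F_j$ with $j\in X$, so it has weight $\lambda-w_X\alpha_i$. If $t\ne0$, then $\Theta$ negates $w_X\alpha_i$ by Lemma \ref{lem:corner}(3), and so $i\in I_{ns}$.

For $u\in Y$ set $y(u)=\sum_af(x_au)y_a\in U^-$, so that $\langle y(u),x\rangle=f(xu)$ for $x\in U^+$. The map $y$ is injective because $V(\lambda)$ is simple. Both $y(v')$ and, by \eqref{eq:rT}, $T_{w_X}^{-1}(F_i)$ have weight $-w_X\alpha_i$ and are orthogonal to $\sum_{j\in X}E_jU^+$. Using the anti-isomorphism $U^+\to U^-$, $E_l\mapsto F_l$, one sees that the space of such elements has the same dimension as
\begin{align*}
 \Big(U^-\big/\sum_{j\in X}U^-F_j\Big)_{-w_X\alpha_i}\cong V(\lambda)_{w_X(\lambda-\alpha_i)} .
\end{align*}
This dimension is one. Hence $y(v')$ is a nonzero multiple of $T_{w_X}^{-1}(F_i)$.

Formula \eqref{eq:entry} for $v=F_iv_\lambda$ now reads
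\begin{align*}
 \ell_{f,v}=\big(y(v')K_{w_X\alpha_i-\alpha_{\tau(i)}}+t'E_{\tau(i)}K_{\tau(i)}^{-1}+tK_{\tau(i)}^{-1}\big)K_{\tau\lambda-\lambda}
\end{align*}
with $t'\ne0$. Remove the factor $K_{\tau\lambda-\lambda}\in U^0_\Theta$ and apply $T_{w_X}$. The result is a nonzero multiple of $B_iK_{\alpha_i+\Theta\alpha_i}$, for some $c_i\ne0$ and some $s_i$ proportional to $t$. By \eqref{eq:TA} we get $B_i\in\cA$.

It remains to prove the last claim, which is clear for $i\in X$. Since $kF_j=-E_{\tau(j)}k$ for $j\in X$, the map $k$ preserves $Y\oplus\F v_\lambda$. It induces a bijection $k'$ of the quotient $Y$ which sends the weight $\eta$ to $w_X\eta$. For $v\in Y_\eta$, formula \eqref{eq:entry} gives
\begin{align*}
 \ell_{f,v}\equiv\sum_{|b|\in Q_X}y(k'x_bv)\cdot K_{-w_X(\eta+|b|)}\psi^{-1}(y_b)K_{\tau\eta}\pmod{U^\ge}.
\end{align*}
The factor to the right of $y(k'x_bv)$ lies in $\cH^+$, and it is invertible for $|b|=0$. As $\cE+U^\ge$ is a right $\cH^+$-module, descending induction on $\eta$ shows that $y(k'v)\in\cE+U^\ge$. Hence $y(Y)\subseteq\cE+U^\ge$, and $y(Y)$ contains $F_i$.
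\end{proof}

\subsection{The conditions on the diagram and the parameters}

\begin{lem}\label{lem:conditions}
The pair $(X,\tau)$ and the parameters from Lemma \ref{lem:Bi} satisfy {\upshape(K1)}, {\upshape(K2)} and {\upshape(K3)}.
\end{lem}
\begin{proof}
\textbf{(K1).} Suppose that $\Theta\alpha_i=-\alpha_i-\alpha_j$ and $a_{ij}=-1$. Then $\tau(i)=i\notin X$ and $j\in X$. The equality $(\Theta\alpha_i,\alpha_j)=(\alpha_i,\alpha_j)$ gives $a_{ji}=-1$. By \eqref{eq:rT} there is $c\neq0$ with
\begin{align*}
 B_i=F_i-c\,(E_jE_i-q_i^{-1}E_iE_j)K_i^{-1}.
\end{align*}
Write $[n]=(q_i^n-q_i^{-n})/(q_i-q_i^{-1})$ and set $b=B_i^2F_j-[2]B_iF_jB_i+F_jB_i^2\in\cA$. Let $v=v_{N\varpi_i}$. One has
\begin{align*}
 F_jv=0,\qquad B_i^2v=F_i^2v,\qquad B_iF_jB_iv=F_iF_jF_iv+c\,q_i^{-N}[N]v .
\end{align*}
By the Serre relation, $bv=-c\,q_i^{-N}[2][N]v$. Since $kv\in\F^\times v$ and $k$ is injective, it follows that $\psi(b)v=-c\,q_i^{-N}[2][N]v$.

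We now compute directly in the twisted module $V(N\varpi_i)^\psi$. There $v$ is annihilated by $F_i,F_j,E_j$, and $K_iv=q_i^{-N}v$. So
\begin{align*}
 B_iv=-c\,q_i^NE_jE_iv,\qquad F_iB_iv=0,\qquad F_iF_jB_iv=-c\,q_i^N[N]v .
\end{align*}
The coefficient of $v$ in $\psi(b)v$ is therefore $c\,q_i^N[2][N]$. This forces $q_i^{2N}=-1$, a contradiction.

\smallskip\noindent\textbf{(K2).} Suppose that $(\alpha_i,\Theta\alpha_i)=0$ and $j=\tau(i)\ne i$. Write $w_X\alpha_j=\alpha_j+\beta$ with $\beta\in Q_X\cap Q^+$. Then $\tau\beta=-w_X\beta=\beta$. The numbers $(\alpha_i,\alpha_j)$ and $(\alpha_i,\beta)$ are nonpositive with sum zero, so both vanish. Hence $(\alpha_j,\beta)=0$. As $w_X$ is an isometry we get $(\beta,\beta)=0$, and so $\beta=0$.

Thus $a_{ij}=0$, $B_i=F_i-c_iE_jK_i^{-1}$ and $B_j=F_j-c_jE_iK_j^{-1}$. One obtains
\begin{align*}
 (q_i-q_i^{-1})[B_i,B_j]=c_jK_iK_j^{-1}-c_iK_jK_i^{-1}+(c_i-c_j)K_i^{-1}K_j^{-1}.
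\end{align*}
By Lemma \ref{lem:corner}(2), the elements $(K_iK_j^{-1})^{\pm1}$ lie in $\cA$ and $K_i^{-1}K_j^{-1}$ does not. Hence $c_i=c_j$.

\smallskip\noindent\textbf{(K3).} Let $i,j\in I_{ns}$ be distinct with $s_j\ne0$. Let $v=v_{N\varpi_j}$, let $f$ be the coefficient of $v$, and set $f'=f\circ k$. Then $f'(v)\ne0$. Applying $f$ to $B_jkv=k\psi(B_j)v$ gives
\begin{align*}
 s_jq_j^{-N}f'(v)=c_jq_j^Nf'(F_jv)+s_jq_j^Nf'(v),
\end{align*}
so $f'(F_jv)\ne0$. On the other hand $f\circ B_i=s_if$, because $N\varpi_j-\alpha_i$ is not a weight. Hence $f'\circ\psi(B_i)=s_if'$. Thus $s_i$ is an eigenvalue of $\psi(B_i)$ on $U_iF_jv\cong V_n$, where $n=-a_{ij}$. As $V_n^\psi\cong V_n$, this means $p_{i,n}(s_i,s_i)=0$. Now apply Lemma \ref{lem:eigen}.
\end{proof}

\begin{thm}\label{thm:rigid}
For every reflection family there is a K-datum $\bd$, with the given $\tau$, such that each $k_M$ is a nonzero scalar multiple of the action of $k_\bd$ on $M$.
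\end{thm}
\begin{proof}
By Lemmas \ref{lem:X}--\ref{lem:conditions}, any $\xi$ as in (K4) completes $(X,\tau,\bc,\bs)$ to a K-datum $\bd$. On a member $V(\lambda)$, both $k$ and $k_\bd$ are $\coid$-linear maps $V(\lambda)^\psi\to V(\lambda)$. Both send $v_\lambda$ to a nonzero multiple of $T_{w_X}^{-1}v_\lambda$. By Lemma \ref{lem:generate} they are proportional.
\end{proof}

\section{The classification of universal K-matrices}\label{sec:class}

\subsection{The Kac-Moody case}
We can now combine the results of the last two sections.

\begin{thm}\label{thm:KM}
Let $\g$ be a symmetrizable Kac-Moody algebra and $\tau$ a diagram automorphism.
\begin{enumerate}
\item The map $\bd\mapsto k_\bd$ is a bijection from the K-data with diagram automorphism $\tau$ onto the invertible solutions of \eqref{eq:fus} in $\sU$.
\item The invertible solutions of \eqref{eq:RE} in $\sU$ are the elements $zk_\bd$ with $z\in\sU$ central and invertible.
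\item The algebra $\coid$ is the largest right coideal whose elements satisfy $bk_\bd=k_\bd\psi(b)$. It is generated by $U^0_\Theta$ and the entries of $\cR\,(k_\bd)_2\,\cP_{21}$.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem \ref{thm:quasiK} and Proposition \ref{prop:exist}, each $k_\bd$ solves \eqref{eq:fus}. Hence $zk_\bd$ solves \eqref{eq:RE}. Conversely, an invertible solution of \eqref{eq:RE} defines a reflection family, so (2) follows from Theorem \ref{thm:rigid}.

Suppose that $zk_\bd$ solves \eqref{eq:fus}. Then $\Delta(z)=z\ot z$. Let $z(\lambda)$ be the scalar by which $z$ acts on $V(\lambda)$. We get $z(\lambda+\mu)=z(\lambda)z(\mu)$, and also $z(2\varpi_i-\alpha_i)=z(\varpi_i)^2$ because $V(2\varpi_i-\alpha_i)$ occurs in $V(\varpi_i)^{\ot2}$. So $z$ is given by a character of $P/Q$. Thus $zk_\bd=k_{\bd'}$, where $\bd'$ arises from $\bd$ by replacing $\xi$ with $z\xi$. This proves surjectivity in (1).

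By \eqref{eq:kv} the element $k_\bd$ determines $X$ and the restriction of $\xi$ to $w_XP^+$. By (K4) it determines $\xi$ and $\bc$. It also determines $\bs$, since for $i\in I_{ns}$ the element $u=K_i^{-1}$ does not satisfy $uk_\bd=k_\bd\psi(u)$. This proves injectivity.

The first part of (3) is Proposition \ref{prop:max}. Apply Section \ref{sec:rigid} to the reflection family defined by $k_\bd$. By \eqref{eq:kv} it returns the subset $X$ of $\bd$. By Lemma \ref{lem:L} and maximality we have $\cE\subseteq\coid$. Lemma \ref{lem:Bi} now gives $B_i\in\cE+(\coid\cap U^\ge)=\cE+\cH^+$. As $\cH\subseteq\cE$, we get $\cE=\coid$.
\end{proof}

In particular, invertible solutions exist if and only if $\tau^2=\id$, since $(\emptyset,\tau)$ then satisfies (K1). For Satake diagrams of finite type, coideals defined by L-operators were compared with $\coid$ by other methods in \cite{DCM}.

\subsection{The finite case}
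From now on $\g$ is of finite type and all modules are finite dimensional objects of $\Oint$. For a K-datum $\bd$ set
\begin{align*}
 \cK_\bd=k_\bd h^{-1}=\Xf\,\xi\,T_{w_X}^{-1}\,T_{w_0}^{-1}.
\end{align*}
Let $\cK$ be a $\varphi$-universal K-matrix for a right coideal subalgebra $C$. In \cite{Kol20} and \cite{RV}, quasitriangularity of $(C,\cK)$ requires in addition that $\cR^\varphi\cK_2\cR_{21}$ lies in a completion of $C\ot U$. We take this to mean that it acts on each $M\ot M'$ as an element of $C\ot\End(M')$.

\begin{cor}\label{cor:finite}
Let $\varphi$ be a diagram automorphism and $\tau=\varphi\tau_0$.
\begin{enumerate}
\item The map $\bd\mapsto\cK_\bd$ is a bijection from the K-data with diagram automorphism $\tau$ onto the $\varphi$-universal K-matrices. These are all the nonzero solutions of \eqref{eq:fusK}.
\item The element $\cK_\bd$ is a $\varphi$-universal K-matrix for a right coideal subalgebra $C$ if and only if $C\subseteq\varphi^{-1}(\coid)$.
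\item In this case $(C,\cK_\bd)$ is quasitriangular if and only if $C$ and $\varphi^{-1}(\coid)$ have the same image in $\End(M)$ for every module $M$.
\end{enumerate}
\end{cor}
\begin{proof}
The bijection and (2) follow from Theorem \ref{thm:KM} and Lemma \ref{lem:gauge}. Let $\cK\ne0$ solve \eqref{eq:fusK}. Evaluation on $M\ot V(0)$ shows that $\cK$ acts on $V(0)$ as $1$. So $\Delta(\cK)$ fixes the canonical invariant element of $M\ot M^*$. By \eqref{eq:fusK} this element lies in $\cK(M)\ot M^*$. Hence $\cK$ is invertible.

For (3), observe that $(\varphi\ot\id)(\cR^\varphi(\cK_\bd)_2\cR_{21})=\cR\,(k_\bd)_2\cP_{21}h_2^{-1}$. So $(C,\cK_\bd)$ is quasitriangular if and only if the image of $\varphi(C)$ in each $\End(M)$ contains the images of all entries. By Lemma \ref{lem:corner}(1) the entries include $K_{\lambda+\Theta\lambda}$ for all $\lambda\in P^+$. On $M$, every element of $U^0_\Theta$ acts as a polynomial in these. Now apply Theorem \ref{thm:KM}(3).
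\end{proof}

\begin{rema}
The algebra $\varphi^{-1}(\coid)$ is the coideal subalgebra for the generalized Satake diagram $(\varphi^{-1}(X),\tau)$ with permuted parameters. So Corollary \ref{cor:finite} proves the second part of the conjecture in \cite[Section 1.1]{RV}, up to completion. By (3) this qualification cannot be dropped. For example, the usual freedom in the choice of the Cartan part does not affect quasitriangularity.

For $\varphi=\id$, the nonzero solutions of \eqref{eq:fusK} correspond to the characters of the braided dual of $U$, see \cite{KS}. Part (1) thus gives the classification asked for in \cite[Section 4.4]{BK}.
\end{rema}

\section{Matrix solutions of the reflection equation}\label{sec:matrix}
In this section we extend a solution on one module to a reflection family. The main point is that its fused powers permute the submodules of the tensor powers.

\subsection{Fusion}
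For a linear map $H:Y\to Y'$ between modules set
\begin{align*}
 e(H)=\cR\,H_2\,\cR_{21}\in U\ot\Hom(Y,Y'),
\end{align*}
and let $C_H\subseteq U$ be the algebra generated by the matrix entries of $e(H)$. It is a right coideal subalgebra because $(\Delta\ot\id)(e(H))=\cR_{23}e(H)_{13}\cR_{32}$. For a second linear map $G:M\to M'$ define
\begin{align*}
 G*H=G_1\,e(H)=(G\ot1)\,\rh\,(H\ot1)\,\rh:\ M\ot Y\to M'\ot Y'.
\end{align*}
By \eqref{eq:hex} and the Yang-Baxter equation, the product $*$ is associative. We say that the ordered pair $(G,H)$ \emph{satisfies the reflection equation} if
\begin{align}\label{eq:REpair}
 G_1\,e(H)=e(H)\,G_1 .
\end{align}
This says that $G$ is $C_H$-linear. It is also equivalent to $(G*H)\rh=\rh(H*G)$. For $G=H:V\to V^\varphi$ it is equation \eqref{eq:REK} on $V\ot V$.

Let $J:V\to V'$ be a linear isomorphism such that $(J,J)$ satisfies the reflection equation. Set $J^{(n)}=J*\dots*J:V^{\ot n}\to V'^{\ot n}$ and $\Omega=\cR\cR_{21}=\rh^2$.

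\begin{lem}\label{lem:fusion}
For all $m,n\ge1$ the pair $(J^{(m)},J^{(n)})$ satisfies the reflection equation. Hence $J^{(m+n)}$ intertwines the actions of $\Omega$ on $V^{\ot m}\ot V^{\ot n}$ and on $V'^{\ot m}\ot V'^{\ot n}$.
\end{lem}
\begin{proof}
The map $J^{(m)}$ is a composition of braidings and of maps $J\ot\id$. All of these are $C_J$-linear because $C_J$ is a right coideal. Associativity, applied to $\id*H*J$, gives $e(H*J)=e(H)_{12}\,(\Delta\ot\id)(e(J))$. By induction $C_{J^{(n)}}\subseteq C_J$, which proves the first claim. The second follows by applying the first to $(m,n)$ and to $(n,m)$.
\end{proof}

\subsection{The induced diagram automorphism}
Call a module \emph{faithful} if for each connected component of the Dynkin diagram some $E_i$ from that component acts nontrivially. Let $\Omega_V\in U\ot\End(V)$ be the evaluation of $\Omega$ on $V$ in the second factor.

\begin{lem}\label{lem:dense}
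Let $V$ be faithful and let $D\subseteq U$ be the algebra generated by the entries of $\Omega_V$. Then $D$ and $U$ have the same image in $\End(M)$ for every module $M$.
\end{lem}
\begin{proof}
Since $\Omega$ commutes with $\Delta(U)$, one has
\begin{align*}
 (S(u_{(1)})\ot1)\,\Omega_V\,(u_{(2)}\ot1)=(1\ot u_{(1)})\,\Omega_V\,(1\ot S(u_{(2)})).
\end{align*}
So $D$ and its image $\bar D$ are stable under the right adjoint action. Being finite dimensional, $\bar D$ contains the inverse of each of its elements which is invertible in $\End(M)$.

Suppose that $K_\mu\in\bar D$ and $(\mu,\alpha_i)\ne0$. Then $K_\mu\ract F_i$ and $K_\mu\ract E_i$ are nonzero multiples of $F_iK_\mu$ and $E_iK_i^{-1}K_\mu$. Hence $F_i$, $E_iK_i^{-1}$ and, by \eqref{eq:EF}, $K_i^{-2}$ lie in $\bar D$.

If $\nu$ is the lowest weight of a simple summand of $V$, then $K_{-2\nu}$ is an entry of $\Omega_V$. By faithfulness the above argument starts in each component of the Dynkin diagram, and it propagates along edges. So $F_i,E_iK_i^{-1},K_i^{-2}\in\bar D$ for all $i\in I$. The $K_i^{-2}$ separate the weights of $M$, so $\bar D$ also contains the image of $U^0$.
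\end{proof}

\begin{lem}\label{lem:delta}
Let $V$ and $V'$ be faithful. Then there is a diagram automorphism $\varphi$ with the following property. For all $n\ge1$ and each simple submodule $Y\subseteq V^{\ot n}$, the space $J^{(n)}(Y)$ is a submodule of $V'^{\ot n}$ isomorphic to $Y^\varphi$.
\end{lem}
\begin{proof}
Fix $m\ge1$ and let $G=\bigoplus_{n\le m}J^{(n)}:M\to M'$, where $M=\bigoplus_{n\le m}V^{\ot n}$ and $M'=\bigoplus_{n\le m}V'^{\ot n}$. The element $e=e(J)$ has an inverse in $U\ot\Hom(V',V)$. By Lemma \ref{lem:fusion}, the map $G_1e=eG_1$ intertwines the actions of $\Omega$ on $M\ot V$ and on $M'\ot V'$. Therefore
\begin{align*}
 G_1^{-1}\Omega_{V'}G_1=e\,\Omega_V\,e^{-1},\qquad G_1\Omega_VG_1^{-1}=e^{-1}\Omega_{V'}\,e .
\end{align*}
The entries of the right hand sides lie in $U$. By Lemma \ref{lem:dense}, conjugation by $G$ maps the image of $U$ in $\End(M)$ onto the image of $U$ in $\End(M')$. So $G$ induces a bijection between the submodules of $M$ and those of $M'$. Two simple submodules are isomorphic if and only if they have the same annihilator, and hence if and only if their images are isomorphic.

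Let $\Lambda$ be the lattice generated by the weights of $V$. It contains $Q$. Tensor products decompose as in the classical case, where $V$ corresponds to a faithful representation of the semisimple group with character lattice $\Lambda$. So the highest weights occurring in the tensor powers of $V$ form the set $\Lambda\cap P^+$. Define $\Lambda'$ in the same way for $V'$. As $m$ was arbitrary, we obtain a bijection $\delta:\Lambda\cap P^+\to\Lambda'\cap P^+$ such that $J^{(n)}$ maps every copy of $V(\lambda)$ onto a copy of $V(\delta\lambda)$.

Let $Y\subseteq V^{\ot m}$ and $Z\subseteq V^{\ot n}$ be copies of $V(\lambda)$ and $V(\mu)$. The map $J^{(m+n)}=J^{(m)}*J^{(n)}$ sends $Y\ot Z$ onto $J^{(m)}(Y)\ot J^{(n)}(Z)$ and intertwines $\Omega$. On a summand $V(\nu)$ of $Y\ot Z$, the operator $\Omega$ acts as $q^{\gamma(\lambda)+\gamma(\mu)-\gamma(\nu)}$, where $\gamma(\nu)=(\nu,\nu+2\rho)$. The smallest exponent is $-2(\lambda,\mu)$, and it occurs only for $\nu=\lambda+\mu$. Comparing with the image, we obtain
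\begin{align*}
 \delta(\lambda+\mu)=\delta\lambda+\delta\mu,\qquad(\delta\lambda,\delta\mu)=(\lambda,\mu).
\end{align*}
So $\delta$ extends to a linear isometry of $P_\Q$.

For regular $\lambda\in\Lambda\cap P^+$ the module $V(2\lambda-\alpha_i)$ occurs in $V(\lambda)^{\ot2}$. Hence $V(2\delta\lambda-\delta\alpha_i)$ occurs in $V(\delta\lambda)^{\ot2}$, and $\delta\alpha_i\in Q^+$. The same holds for $\delta^{-1}$. Thus $\delta$ permutes the simple roots and is a diagram automorphism. Since $V(\delta\lambda)\cong V(\lambda)^{\delta^{-1}}$, we may take $\varphi=\delta^{-1}$.
\end{proof}

\subsection{The classification of matrix solutions}
In the following theorem it is not assumed that $V'$ is a twist of $V$. This is part of the conclusion.

\begin{thm}\label{thm:matrix}
Let $\g$ be of finite type and let $V,V'$ be faithful finite dimensional modules. A linear isomorphism $J:V\to V'$ satisfies
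\begin{align*}
 (J\ot1)\,\rh\,(J\ot1)\,\rh=\rh\,(J\ot1)\,\rh\,(J\ot1)
\end{align*}
if and only if $J=\pi\circ(\cK_\bd)_V$ for a K-datum $\bd=(X,\tau,\bc,\bs,\xi)$ and an isomorphism of $U$-modules $\pi:V^{\tau\tau_0}\to V'$.
\end{thm}
\begin{proof}
Maps of this form are solutions by Corollary \ref{cor:finite} and the naturality of the braiding.

Conversely, let $J$ be a solution and let $\varphi$ be as in Lemma \ref{lem:delta}. For each $n$ and each simple submodule $Y\subseteq V^{\ot n}$ choose an isomorphism of $U$-modules $\pi_Y:Y^\varphi\to J^{(n)}(Y)$. Set $J_Y=\pi_Y^{-1}\circ J^{(n)}|_Y\in\mathrm{GL}(Y)$. By Lemma \ref{lem:fusion} and naturality, any two of the maps $J_Y$ satisfy \eqref{eq:REK}. The highest weights of the modules $Y$ exhaust $\Lambda\cap P^+$, which contains $NP^+$ for $N=|P/Q|$.

By Lemma \ref{lem:gauge}, the pairs $(Y,J_Yh)$ thus form a reflection family for $\tau=\varphi\tau_0$. Theorem \ref{thm:rigid} provides a K-datum $\bd$ and scalars $z_Y\ne0$ with $J_Y=z_Y(\cK_\bd)_Y$. Write $V$ as a direct sum of simple submodules $Y$, and let $\pi$ be the direct sum of the maps $z_Y\pi_Y$. Then $J=\pi\circ(\cK_\bd)_V$.
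\end{proof}

Taking $V'=V^\varphi$ and applying Schur's lemma, we obtain the following.

\begin{cor}\label{cor:RV}
Let $\g$ be simple and let $\lambda\in P^+$ be a nonzero weight which is not fixed by any nontrivial diagram automorphism. Then the invertible solutions of \eqref{eq:REK} on $V(\lambda)$ are exactly the nonzero scalar multiples of the maps $(\cK_\bd)_{V(\lambda)}$, where $\bd$ is a K-datum with $\tau\tau_0=\varphi$.
\end{cor}

\begin{rema}
Corollary \ref{cor:RV} covers the vector representation in all types except $D$, including the exceptional types. For these it is the first part of the conjecture in \cite[Section 1.1]{RV}, with the parameters predicted there.

In type $D$, Theorem \ref{thm:matrix} gives the same conclusion up to the operator $\pi$ which interchanges the two middle weight vectors. This factor is needed. Indeed, $\pi$ itself solves the twisted reflection equation and preserves the lowest weight space. On the other hand, $\cK_\bd$ maps that space to the space of weight $w_X\lambda$. So $\cK_\bd$ could be proportional to $\pi$ only for $X=I$, and in that case $\cK_\bd$ is central.
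\end{rema}

\end{document}
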